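\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\An}{An}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
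\numberwithin{equation}{section}
\begin{document}

\title{\textbf{Sparse Erd\H{o}s--R\'enyi digraph:\\ optimal delocalization and the transition at the unit circle}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how the $\ell^\infty$-norm of an eigenvector of the directed Erd\H{o}s--R\'enyi graph depends on its eigenvalue $\lambda\neq0$, down to bounded expected degree $d>1$. For fixed $d$, all eigenvectors with $|\lambda|>1$ are completely delocalized. Inside the unit disc, every normalized eigenvector has $\norm{\bu}_\infty^2=N^{-1+\gamma+o(1)}$ with an explicit exponent $\gamma(\lambda)\in(0,1]$. For general sparse matrices with independent entries, we prove delocalization away from zero as soon as $d$ exceeds a constant. For $d\geq C\log N$ we obtain the optimal bound $\norm{\bu}_\infty^2\leq C(\log N)/N$ for all eigenvectors.
\end{abstract}

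\tableofcontents

\section{Introduction}

The spread of its eigenvectors is a basic test of whether a sparse random graph behaves like a dense random matrix. A vector $\bu\in\C^N$ with $\norm{\bu}_2=1$ is \emph{completely delocalized} if $\norm{\bu}_\infty^2\leq N^{-1+o(1)}$. The delocalization is called \emph{optimal} if $\norm{\bu}_\infty^2\leq C(\log N)/N$, which is the order attained by a uniformly distributed unit vector.

For the undirected Erd\H{o}s--R\'enyi graph with $N$ vertices and expected degree $d$, complete delocalization holds for $d\geq C\log N$ \cite{HKM}. On the scale $d\asymp\log N$ it breaks down near the spectral edges and at zero, while it survives in the rest of the spectrum for $d\gg\sqrt{\log N}$ \cite{ADK1,ADK2}. Optimal delocalization in the bulk is known for $d\geq C(\log N)^2$ \cite{HK}. An averaged form of delocalization holds whenever $d\to\infty$ \cite{BCHHK}.

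This paper is about the directed graph, whose adjacency matrix $A$ has i.i.d.\ Bernoulli entries with mean $d/N$. We denote its eigenvalues by $\lambda$ and put $w=\lambda/\sqrt d$. For dense matrices with independent entries, delocalization was proved in \cite{RV,AEK}, and the optimal bound in \cite{CL}. He \cite{He} treated the digraph with $d\geq N^c$. The closest predecessor of this paper is the work of Alt and Timhadjelt \cite{AT}. For a general class of sparse matrices, they prove complete delocalization for $\delta\leq|w|\leq1-\delta$ if $d\geq C(\log N)^{12/13}$, and up to the spectral edge if $d\geq C(\log N)^{24/25}$. For the digraph with $d\geq(1+\delta)\log N$, their result includes the origin. Henheik and Knowles \cite[Remark 1.4]{HK} subsequently obtained optimal delocalization for the digraph, in any deterministic basis, for $|w|\leq1-\delta$ and $C(\log N)^2\leq d\leq N^{1-\delta}$. For bounded $d$, the limiting eigenvalue distribution exists \cite{SSS} and its outer radius is $\sqrt d$ \cite{CZ}. Eigenvectors in this regime have been studied with the non-rigorous cavity method \cite{MNR,MN}.

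We prove two theorems. The first concerns the class of matrices from \cite{AT}. Away from zero, it replaces both lower bounds on $d$ by a constant, and the factor $N^{o(1)}$ by $C\log N\,(1+d^{-1}\log N)$. For $d\geq C\log N$, it gives optimal delocalization on the whole spectrum, including the edge and the origin.

The second theorem concerns $A$, for every $d>1$, and identifies what ``away from zero'' has to mean. Let $d_*\in(0,1)$ be the dual branching parameter, defined by $d_*\ee^{-d_*}=d\ee^{-d}$. For fixed $d$, a normalized eigenvector with $\lambda\neq0$ satisfies
\[
\norm{\bu}_\infty^2=
\begin{cases}
N^{-1+o(1)} & \text{if } |\lambda|>1,\\
N^{-1+2\log|\lambda|/\log d_*+o(1)} & \text{if } \sqrt{d_*}<|\lambda|<1,\\
N^{-o(1)} & \text{if } |\lambda|\leq\sqrt{d_*}.
\end{cases}
\]
The mechanism is as follows. About $Nd_*^k$ vertices have a set of ancestors that is a tree of depth $k$, and each step up such a tree multiplies the eigenvector entry by $1/\lambda$.

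The proofs in \cite{AT,HK} go through a local law for the Hermitization. Except in Section \ref{sec:near}, we work with exact kernels instead. If a few rows of $A-\lambda$ are deleted, the eigenvector lies in a kernel of small dimension which, for fixed $\lambda$, is independent of these rows. Deleting rows or columns in this way goes back to Rudelson and Vershynin \cite{RV}. Our observation is that, by Warren's theorem on sign patterns \cite{War}, these kernels admit a net of polynomial size as $\lambda$ ranges over all of $\C$. Hence no estimate on small singular values is needed, only a bound on geometric multiplicities. To obtain that bound we follow the corank along growing minors and control supports through unique neighbours, as in \cite{CTV,CV}. For small $d$ we add vertices of high degree last, an idea from \cite{FKSS,SSS}. Near zero we use the Hermitized resolvent, as in \cite{AEK,AT}, with a bootstrap in the spectral scale in the spirit of \cite{ESY}. There a small ball estimate takes the place of concentration.

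\section{Main results}

We use the matrix model of \cite{AT},
\begin{equation}\label{eq:M}
M=X+f(\be\be^*-1/N),\qquad \be=N^{-1/2}(1,\dots,1)^*,
\end{equation}
where $f\in\C$ is deterministic with $|f|\leq\sqrt N$, and $X$ is as follows.

\begin{defi}[Sparse matrix]\label{def:X}
Fix $K\geq1$ and let $1\leq d\leq N/2$. The entries of $X\in\C^{N\times N}$ are independent and centred. They satisfy $|X_{xy}|\leq Kd^{-1/2}$, $\E|X_{xx}|^2\leq K/N$, and $\E|X_{xy}|^2=1/N$ for $x\neq y$.
\end{defi}

A statement holds \emph{with high probability} if its probability is $1-o(1)$. It holds \emph{with very high probability} if, for each $\nu>0$, its probability is at least $1-\cC N^{-\nu}$. The calligraphic constants $\cC$ and $\cD$ may depend on $\nu$. All results apply to left and right eigenvectors, and \emph{normalized} means $\norm{\bu}_2=1$.

\subsection{Eigenvector delocalization for $M$}

\begin{thm}[Optimal delocalization]\label{thm:M}
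Fix $\delta\in(0,1)$. There are constants $\cC,\cD$ such that the following holds with very high probability.
\begin{enumerate}[label=(\roman*)]
\item If $d\geq\cD$, every normalized eigenvector $\bu$ of $M$ with eigenvalue $|w|\geq\delta$ satisfies
\[
\norm{\bu}_\infty^2\leq\cC\,\frac{\log N}{N}\Bigl(1+\frac{\log N}{d}\Bigr).
\]
\item If $d\geq\cD\log N$, every normalized eigenvector $\bu$ of $M$ satisfies $\norm{\bu}_\infty^2\leq\cC(\log N)/N$.
\end{enumerate}
\end{thm}

Part (i) contains parts (ii) and (iii) of \cite[Theorem 2.1]{AT}. It also covers the outlier near $f$.

\subsection{Eigenvectors of the Erd\H{o}s--R\'enyi digraph}

Let $p=d/N$, and let $A$ have i.i.d.\ Bernoulli$(p)$ entries. We write $\mathbb G$ for the digraph with an edge $x\to y$ whenever $A_{xy}=1$. The matrix $A/\sqrt{d(1-p)}$ is of the form $X+f\be\be^*$, so Theorem \ref{thm:M} applies to it. For $d>1$ and $\lambda\neq0$, define
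\begin{equation}\label{eq:gamma}
\gamma(\lambda)=\min\Bigl\{1,\frac{2\log_+(1/|\lambda|)}{\log(1/d_*)}\Bigr\},\qquad\text{where } d_*\in(0,1),\quad d_*\ee^{-d_*}=d\ee^{-d}.
\end{equation}
Note that $cd\leq\log(1/d_*)\leq d$ for $d\geq1+\delta$, with $c=c(\delta)>0$.

\begin{thm}[Delocalization exponent]\label{thm:A}
Fix $\delta,\eps\in(0,1)$ and let $1+\delta\leq d\leq2\log N$. With high probability, every normalized eigenvector $\bu$ of $A$ with eigenvalue $\lambda\neq0$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $|\lambda|\geq1+\delta$, then $\norm{\bu}_\infty^2\leq(\log N)^{C\log(2d)}/N$, where $C=C(\delta)$.
\item If $\bigl||\lambda|-1\bigr|\geq1/\log N$, or if $d\to\infty$, then $\norm{\bu}_\infty^2\leq N^{-1+\gamma(\lambda)+\eps}$.
\item $\norm{\bu}_\infty^2\geq\ee^{-d}N^{-1+\gamma(\lambda)-\eps}$.
\end{enumerate}
\end{thm}

The exponents in (ii) and (iii) match whenever $d=o(\log N)$. The threshold for complete delocalization can be read off in the entire subcritical range.

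\begin{corollary}[Threshold]\label{cor:threshold}
Fix $\delta\in(0,1)$ and let $1+\delta\leq d\leq(1-\delta)\log N$. With high probability the following holds.
\begin{enumerate}[label=(\roman*)]
\item If $d\to\infty$ and $r=\ee^{-o(d)}$ is deterministic, all eigenvectors of $A$ with $|\lambda|\geq r$ are completely delocalized.
\item Every normalized eigenvector with $0<|\lambda|\leq\ee^{-\delta d}$ has $\norm{\bu}_\infty^2\geq N^{-1+c}$, where $c=c(\delta)>0$.
\end{enumerate}
\end{corollary}

The next result shows that the term $(\log N)/d$ in Theorem \ref{thm:M} is needed. In particular, the order $(\log N)/N$ is exact for $d=b\log N$ with fixed $b\in(0,1)$.

\begin{prop}[Sharpness of the rate]\label{prop:rate}
Fix $\delta\in(0,1)$. There are constants $c,C>0$ such that, for $C\leq d\leq(1-\delta)\log N$, with high probability every normalized eigenvector of $A$ with $\delta\sqrt d\leq|\lambda|\leq2\sqrt d$ satisfies
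\[
\norm{\bu}_\infty^2\geq c\,\frac{(\log N)^2}{Nd\,\log^2(2d^{-1}\log N)}.
\]
\end{prop}

\begin{remark}[The hypotheses]
For fixed $d$, the unit circle must be excluded in Theorem \ref{thm:A} (ii). Indeed, with probability bounded away from zero there is a vertex whose only incoming edge is a loop, and it supports an eigenvector with $\lambda=1$. The condition $d\geq\cD\log N$ in Theorem \ref{thm:M} (ii) has the right order, since $A$ has zero columns for $d\leq(1-\delta)\log N$.
\end{remark}

\begin{remark}[What is not proved]
For fixed $d$, a positive proportion of the eigenvalues lies outside the unit disc \cite{CZ}. We do not prove that nonzero eigenvalues exist inside it. Theorem \ref{thm:A} describes all those that do. Numerically the spectrum fills the disc of radius $\sqrt d$ \cite{MNR}, and a proof of this is left open in \cite{CZ}. For $d\ll\log N$, Theorem \ref{thm:M} (i) and Proposition \ref{prop:rate} differ by the factor $\log^2(2d^{-1}\log N)$. Finally, for general $X$ with $d<\cD\log N$, we do not improve the conditional statement near zero in \cite[Theorem 2.1 (i)]{AT}.
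\end{remark}

\subsection{Notations}

The constants $c,C>0$ may change from line to line. They may depend on quantities declared fixed, but never on $N$ or $d$, and $N$ is always large. We write $[n]=\{1,\dots,n\}$, $\mathbf 1=(1,\dots,1)^*$, and $\be_x$ for the standard basis vectors. For a matrix $Y$, we denote submatrices by $Y_{VW}$ and $Y_V=Y_{VV}$, and the Hilbert--Schmidt norm by $\norm{Y}_{\mathrm{HS}}$. We set $\mult(Y,\lambda)=\dim\ker(Y-\lambda)$. Both models are invariant under transposition, so we only treat right eigenvectors.

An edge $x\to y$ has tail $x$ and head $y$. Walks and paths are directed, and paths do not repeat vertices. Trees, cycles and connectedness refer to the underlying undirected multigraph unless stated otherwise. An \emph{in-tree} is a rooted tree whose edges point towards the root.

\section{Preliminaries}

The three lemmas of this section are proved in Section \ref{sec:proofs_prelim}. The first one handles all spectral parameters at once.

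\begin{lemma}[Net of kernels]\label{lem:net}
There is an absolute constant $C_0$ with the following property. Let $Y_0,Y_1\in\C^{n\times N}$ with $n\leq N$, and let $P(\lambda)$ be the orthogonal projection onto $\ker(Y_0-\lambda Y_1)$. Then there is a set $\mathcal N\subset\C$ with $|\mathcal N|\leq N^{C_0}$ such that each $\lambda\in\C$ has some $\lambda'\in\mathcal N$ with $\norm{P(\lambda)-P(\lambda')}\leq N^{-5}$. In particular, $P(\lambda)$ and $P(\lambda')$ have the same rank.
\end{lemma}

The second lemma bounds geometric multiplicities.

\begin{lemma}[Multiplicities along growing minors]\label{lem:walk}
Let $(\cF_i)_{0\leq i\leq T}$ be a filtration and $\Omega_i\in\cF_i$. Let $M_i$ be $\cF_i$-measurable square matrices of size at most $N$, such that $M_{i+1}$ arises from $M_i$ by appending a column $\mathbf c_i$, a row $\mathbf r_i^\top$ and a diagonal entry. Let $\mathrm S\subset\C$ and $k\geq1$ be an integer. Assume the following.
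\begin{enumerate}[label=(\alph*)]
\item On $\Omega_0$, we have $\mult(M_0,\lambda)\leq T/2$ for all $\lambda\in\mathrm S$.
\item On $\Omega_i$, $i<T$, for each $\lambda\in\mathrm S$ with $\mult(M_i,\lambda)\geq k$, there are $\bu\in\ker(M_i-\lambda)$ and $\bv\in\ker(M_i^\top-\lambda)$ such that, given $\cF_i$, each of the events $\mathbf r_i^\top\bu=0$ and $\mathbf c_i^\top\bv=0$ has probability at most $1/20$.
\end{enumerate}
Then the probability that all $\Omega_i$ occur and $\mult(M_T,\lambda)\geq2k$ for some $\lambda\in\mathrm S$ is at most $N^2\ee^{-k}$.
\end{lemma}

The third lemma is a lower bound on quadratic forms. For a matrix $0\leq R\leq1$, set
\[
s(R)=\sum_{y\in[N]}\min\bigl\{R_{yy},\,(2d/N-R_{yy})_+\bigr\}.
\]

\begin{lemma}[Small ball estimate]\label{lem:ball}
Let $\xi\in\C^N$ have independent entries. Suppose that all but at most one of them are centred, have variance $1/N$, and are bounded by $Kd^{-1/2}$. Then, for deterministic $0\leq R\leq1$ and $\mathbf z\in\C^N$,
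\[
\P\bigl(N\langle\xi-\mathbf z,R(\xi-\mathbf z)\rangle\leq c\,s(R)\bigr)\leq C\ee^{-cs(R)},
\]
where $c,C>0$ depend only on $K$.
\end{lemma}

\section{Eigenvectors of $M$ away from zero}

Set $h_j=\log(\ee N/j)$ for $j\in[N]$, so that $h_j\geq1$ and $jh_j\geq\log N$. We use the norms
\[
\sigma(\bu)=N^{-1/2}\norm{\bu}_2,\qquad
\psi(\bu)=\max_{\emptyset\neq S\subset[N]}\frac{1}{|S|h_{|S|}}\sum_{x\in S}|u_x|.
\]
The $j$-th largest entry of $\bu$ has modulus at most $h_j\psi(\bu)$. Hence
\begin{equation}\label{eq:exp}
\frac1N\sum_y\ee^{|u_y|/(2\psi(\bu))}\leq\frac1N\sum_j(\ee N/j)^{1/2}\leq4.
\end{equation}
In particular, $\sigma(\bu)\leq C\psi(\bu)$ and $N^{-1}\sum_y|u_y|^4\leq C\psi(\bu)^4$. By the Paley--Zygmund inequality,
\begin{equation}\label{eq:PZ}
\psi(\bu)\leq L\sigma(\bu)\quad\Longrightarrow\quad\bigl|\{y:|u_y|\geq\sigma(\bu)/2\}\bigr|\geq cL^{-4}N.
\end{equation}
To absorb the rank one term in \eqref{eq:M}, we consider the space
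\[
E(w)=\{\bu\in\C^N:(X-w)\bu\in\C\mathbf 1\},\qquad\dim E(w)\leq\mult(X,w)+1.
\]
The next two lemmas use only the upper bounds in Definition \ref{def:X}. They therefore also apply to the leading $n\times n$ minors of $X$ and $X^\top$, with $n$ in place of $N$.

\begin{lemma}\label{lem:rows}
Fix $a\in(0,1]$. With very high probability, for all $w\in\C$, $\bu\in E(w)$ and nonempty $S\subset[N]$, writing $j=|S|$ and $t=jh_j+\dim E(w)$,
\begin{equation}\label{eq:rows}
\sum_{x\in S}|(X\bu)_x|\leq\cC\Bigl(\sqrt{jt}\,\bigl(a\psi(\bu)+a^{-1}\sigma(\bu)\bigr)+\frac{t}{\sqrt d}\psi(\bu)\Bigr).
\end{equation}
The constant $\cC$ does not depend on $a$.
\end{lemma}

\begin{proof}
First let $\bu$ be deterministic, and abbreviate $\sigma=\sigma(\bu)$, $\psi=\psi(\bu)$. For $z\in\C$ with $|z|\leq\sqrt d/(8K\psi)$, the bound $\ee^s\leq1+s+s^2\ee^{|s|}$, the Cauchy--Schwarz inequality and \eqref{eq:exp} give
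\[
\log\E\,\ee^{\re z(X\bu)_x}\leq\frac{K|z|^2}{N}\sum_y|u_y|^2\ee^{|u_y|/(8\psi)}\leq C|z|^2\sigma\psi.
\]
The rows are independent, and $|z|\leq\sqrt2\max_{\zeta\in\{\pm1,\pm\ii\}}\re\zeta z$. So the exponential Markov inequality yields, for $s>0$,
\begin{equation}\label{eq:Bernstein}
\P\Bigl(\sum_{x\in S}|(X\bu)_x|>C\bigl(\sqrt{js\sigma\psi}+s\psi/\sqrt d\bigr)\Bigr)\leq4^j\ee^{-s}.
\end{equation}
Note that $\sqrt{\sigma\psi}\leq a\psi+a^{-1}\sigma$.

Now fix $S$ and an integer $0\leq n\leq N$. Put $t=jh_j+n$, and let $\norm{\bu}_*$ be the norm in the large brackets of \eqref{eq:rows}. Condition on the rows of $X$ outside $S$. They determine the spaces
\[
E_S(w)=\{\bu:((X-w)\bu)_x\text{ takes the same value for all }x\notin S\}.
\]
We have $E(w)\subset E_S(w)$ and $\dim E_S(w)\leq\dim E(w)+j$. Apply Lemma \ref{lem:net} to these spaces. For each $w'\in\mathcal N$ with $\dim E_S(w')\leq n+j$, choose a $1/2$-net of the $\norm{\cdot}_*$-unit sphere of $E_S(w')$ with at most $25^{n+j}$ points. Apply \eqref{eq:Bernstein} with $s=\cC t$ to all these points. Since $\binom Nj\leq\ee^{jh_j}$ and $t\geq\log N$, the union bound over the points, $w'$, $S$ and $n$ is affordable. The left side of \eqref{eq:rows} is a seminorm, so with very high probability it is at most $\cC\norm{\cdot}_*$ on each of these spaces $E_S(w')$.

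Finally let $\bu\in E(w)$ and $n=\dim E(w)$. There is such a $w'$ and a vector $\bu'\in E_S(w')$ with $\norm{\bu-\bu'}_2\leq N^{-5}\norm{\bu}_2$. Then $\norm{\bu'}_*\leq2\norm{\bu}_*$ and $\norm{X(\bu-\bu')}_1\leq K\sigma(\bu)\leq K\norm{\bu}_*$. This proves \eqref{eq:rows}.
\end{proof}

Let $\bu\in E(w)$ and write $w\bu=X\bu+b\mathbf 1$ with $b\in\C$. Taking $S=[N]$ in \eqref{eq:rows} gives
\begin{equation}\label{eq:b}
|b|\leq|w|\sigma(\bu)+\cC\Theta,\qquad\Theta=a\psi(\bu)+a^{-1}\sigma(\bu)+d^{-1/2}\psi(\bu).
\end{equation}

\begin{lemma}\label{lem:psi}
Fix $L\geq1$ and $\delta>0$, and let $d\geq\cD$. With very high probability the following holds for all $|w|\geq\delta$ and $\bu\in E(w)$. If the maximum defining $\psi(\bu)$ is attained at a set of size $j$ with $\dim E(w)\leq Ljh_j$, then $\psi(\bu)\leq\cC\sigma(\bu)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:rows} to the maximizing set, for which $t\leq(L+1)jh_j$. After dividing by $jh_j$ we get $|w|\psi(\bu)\leq|b|+\cC\Theta$. By \eqref{eq:b}, $\psi(\bu)\leq\sigma(\bu)+\cC\delta^{-1}\Theta$. If $a$ is small and $\cD$ is large, the terms containing $\psi(\bu)$ on the right are absorbed by the left side.
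\end{proof}

\begin{prop}\label{prop:away}
Fix $\delta>0$ and let $d\geq\cD$. With very high probability, for all $|w|\geq\delta$, we have $\dim E(w)\leq\cC\log N$ and $\psi(\bu)\leq\cC\sigma(\bu)$ for all $\bu\in E(w)$.
\end{prop}

\begin{proof}
Let $n_0=\lfloor N/3\rfloor$. We apply Lemma \ref{lem:walk} to $M_i=X_{[n_0+i]}$ with the natural filtration, $T=N-n_0$, $\mathrm S=\{|w|\geq\delta\}$ and $k=\lceil(\nu+2)\log N\rceil$. Assumption (a) is trivial. Let $\Omega_i$ be the event of Lemma \ref{lem:psi}, with $L=2$, for both $M_i$ and $M_i^\top$.

To check (b), let $w\in\mathrm S$ and $q=\mult(M_i,w)\geq1$. Take an extreme point $\bu$ of the set $\{\bu\in\ker(M_i-w):\norm{\bu}_\infty\leq1\}$. At least $q$ of its entries have modulus one. Otherwise, a nonzero kernel vector vanishing on these entries could be added to and subtracted from $\bu$. Since $h_j$ is decreasing, $\psi(\bu)$ is attained at a set of size $j\geq q$, and $q+1\leq2jh_j$. On $\Omega_i$, Lemma \ref{lem:psi} and \eqref{eq:PZ} thus show that $\bu$ has at least $N/\cC$ nonzero entries.

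For $x\neq y$ and $|z|\leq Kd^{-1/2}$, we have $N^{-1}\leq\E|X_{xy}-z|^2\leq4K^2d^{-1}\P(X_{xy}\neq z)$. So no atom of $X_{xy}$ has mass above $1-d/(4K^2N)$. By Lemma \ref{lem:KR}, $\P(\mathbf r_i^\top\bu=0\mid\cF_i)\leq\cC d^{-1/2}\leq1/20$ if $\cD$ is large. The same argument applies to $M_i^\top$.

Hence, with very high probability, $\dim E(w)\leq2k$ for all $w\in\mathrm S$. As $jh_j\geq\log N$ for all $j$, the second claim follows from Lemma \ref{lem:psi} with $L=2\nu+6$.
\end{proof}

\section{Eigenvectors of $M$ near zero}\label{sec:near}

In this section the non-calligraphic constants depend only on $K$. For $\eta>0$ and $Y\in\C^{N\times N}$, let
\[
Q(Y)=Q_\eta(Y)=\eta^2(Y^*Y+\eta^2)^{-1}.
\]
Then $0\leq Q(Y)\leq1$ and $\Tr Q(Y)=\Tr Q(Y^*)$. Replacing a row of $Y$ by zero increases $Q(Y)$ as a quadratic form, and increases its trace by at most one. If $Y-Y'$ has rank at most two, then $Q(Y)-Q(Y')$ has rank at most four and norm at most one, so that
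\begin{equation}\label{eq:rank}
\sum_y|Q(Y)_{yy}-Q(Y')_{yy}|\leq4.
\end{equation}
Write $Y^{(T)}$ for $Y$ with the columns in $T$ replaced by zero. Schur's complement formula reads
\begin{equation}\label{eq:Schur}
Q(Y)_{xx}=\frac{\eta^2}{\eta^2+\langle Y\be_x,Q((Y^{(x)})^*)Y\be_x\rangle}.
\end{equation}

\begin{prop}\label{prop:near}
There are $\delta_0\in(0,1)$ and a deterministic $\eta_*\in[N^{-1},\cC N^{-1}\log N]$ such that, for $d\geq\cD\log N$ and uniformly in deterministic $|w|\leq\delta_0$, with very high probability
\[
\max_xQ_{\eta_*}(X-w+f\be\be^*)_{xx}\leq C\eta_*.
\]
\end{prop}

\begin{proof}
Let $Y=X-w$ and $k=\lceil\cC\log N\rceil$. Let $\eta_*$ be a power of two with $Lk\leq N\eta_*\leq2Lk$, where $L=L(K)\geq1$ is chosen below. We only consider powers of two $\eta\in[\eta_*,1]$, and set
\[
v=\frac{\Tr Q(Y)}{N\eta},\qquad\Lambda=\frac1\eta\max_x\max\{Q(Y)_{xx},Q(Y^*)_{xx}\}.
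\]

\emph{Step 1: the random input.} For $x\in[N]$, let $Z$ be one of the four matrices $Y$, $Y^*$, $(Y^{(x)})^*$ and $Y+f\be\be^*$. The column $Z\be_x$ is independent of $Z^{(x)}$. It is a deterministic shift of a vector as in Lemma \ref{lem:ball}. So with very high probability, for all $x$, $Z$ and $\eta$, the matrix $R=(\eta_*/\eta)Q((Z^{(x)})^*)$ satisfies
\begin{equation}\label{eq:input1}
s(R)\geq k\quad\Longrightarrow\quad N\langle Z\be_x,RZ\be_x\rangle\geq c\,s(R).
\end{equation}
Next, partition $[N]$ into blocks $T$ with $k\leq|T|\leq2k$. Condition on $Y^{(T)}$ and put $Q_T=Q((Y^{(T)})^*)$. By Markov's inequality, the independent events $\langle X\be_x,Q_TX\be_x\rangle\leq100K\Tr Q_T/N$, $x\in T$, each have probability at least $99/100$. More than half of them fail with probability at most $5^{-k}$. For $x\in T$ we have $Q((Y^{(x)})^*)\leq Q_T$ and $\Tr Q_T\leq N\eta v+2k$. Hence, with very high probability, for each $\eta$ at least half of all $x\in[N]$ satisfy
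\begin{equation}\label{eq:input2}
\langle X\be_x,Q((Y^{(x)})^*)X\be_x\rangle\leq100K(\eta v+2k/N).
\end{equation}
Finally, $\norm{X}_{\mathrm{HS}}^2\leq2KN$ with very high probability, by Bernstein's inequality. The rest of the proof is deterministic.

\emph{Step 2: one scale.} Suppose that at the scale $\eta$,
\begin{equation}\label{eq:hyp}
\Lambda\eta_*\leq d/N,\qquad N\eta_*v\geq2k.
\end{equation}
Then $s$ takes the value $N\eta_*v$ at both $(\eta_*/\eta)Q(Y)$ and $(\eta_*/\eta)Q(Y^*)$. Each matrix $(Z^{(x)})^*$ differs from $Y$ or $Y^*$ by a matrix of rank at most two. So \eqref{eq:rank} gives $s(R)\geq N\eta_*v-4\geq N\eta_*v/2\geq k$. By \eqref{eq:input1} and \eqref{eq:Schur},
\begin{equation}\label{eq:upper}
Q(Z)_{xx}\leq C\eta/v\qquad\text{for all $x$ and all four $Z$.}
\end{equation}
Now insert $Y\be_x=X\be_x-w\be_x$ into \eqref{eq:Schur}, and use \eqref{eq:input2} together with \eqref{eq:upper} for $Z=(Y^{(x)})^*$. For at least half of all $x$ we obtain $\eta/Q(Y)_{xx}\leq\eta+Cv+C|w|^2/v$. Summing over these $x$ gives
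\[
\tfrac12\leq\eta v+Cv^2+C|w|^2.
\]
If $\delta_0$ is small, this and \eqref{eq:upper} imply
\begin{equation}\label{eq:concl}
v\geq c_1,\qquad\Lambda\leq C_1,
\end{equation}
with constants $c_1,C_1$ that do not depend on $L$.

\emph{Step 3: induction.} At $\eta=1$ we have $\Lambda\leq1$ and, by Jensen's inequality, $v\geq(1+\norm{Y}_{\mathrm{HS}}^2/N)^{-1}$. So \eqref{eq:concl} holds at $\eta=1$, after adjusting $c_1$ and $C_1$. Halving $\eta$ changes $\eta/(t^2+\eta^2)$ by a factor of at most two, for all real $t$. Hence \eqref{eq:concl} at $2\eta$ gives $v\geq c_1/2$ and $\Lambda\leq2C_1$ at $\eta$. This implies \eqref{eq:hyp} if $L\geq4/c_1$ and $d\geq4C_1Lk$. By induction, \eqref{eq:upper} and \eqref{eq:concl} hold at $\eta_*$. Taking $Z=Y+f\be\be^*$ completes the proof.
\end{proof}

\section{Eigenvalue multiplicities of $A$}

In this section and the next, $1+\delta\leq d\leq2\log N$ with fixed $\delta>0$.

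\begin{prop}\label{prop:mult}
With high probability, $\mult(A,\lambda)\leq8\log N$ for all $\lambda\neq0$.
\end{prop}

For bounded $d$ we first need a rough bound.

\begin{lemma}\label{lem:rough}
Fix $\beta,d_0>0$ and let $d\leq d_0$. With high probability, $\mult(A_V,\lambda)\leq\beta N$ for all $V\subset[N]$ and $\lambda\neq0$.
\end{lemma}

\begin{proof}
We may assume $\norm{A}_{\mathrm{HS}}^2\leq2dN$. Suppose that $\mult(A_V,\lambda)>\beta N$. Since $A$ has integer entries, $\lambda$ is an algebraic integer and its Galois conjugates have the same multiplicity. So there are at most $1/\beta$ conjugates. By Schur's inequality, each has squared modulus at most $2d_0/\beta$. Thus $\lambda$ lies in a finite set that does not depend on $N$. The product of the conjugates is a nonzero integer, so we may also assume $|\lambda|\geq1$.

Fix such a $\lambda$ and a set $V$, and let $\eta=N^{-1/4}$. Let $Y_n$ be the leading $n\times n$ block of $A_V-\lambda$, and
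\[
D_n=\det(Y_n^*Y_n+\eta^2)=\det\begin{pmatrix}\eta&Y_n\\-Y_n^*&\eta\end{pmatrix},\qquad D_0=1.
\]
Let $x$ be the next vertex of $V$, with new row $\mathbf r^\top$ and new column $\mathbf c$. The Schur complement with respect to the two new indices gives
\[
\frac{D_{n+1}}{D_n}=\det\begin{pmatrix}\eta_1&\zeta\\-\bar\zeta&\eta_2\end{pmatrix}\geq\eta^2+|\zeta|^2,\qquad\zeta=A_{xx}-\lambda-\mathbf r^\top G\mathbf c,
\]
where $\eta_1,\eta_2\geq\eta$ and $G=Y_n^*(Y_nY_n^*+\eta^2)^{-1}$. Since $\norm G\leq1/\eta$,
\[
\E\bigl[|\mathbf r^\top G\mathbf c|\bigm|Y_n\bigr]\leq p^2\sum_{y,z}|G_{yz}|\leq p^2N^{3/2}/\eta=d^2N^{-1/4}.
\]
So, given $Y_n$, we have $|\zeta|\geq1/2$ except with probability $CN^{-1/4}$. More than $\beta N/2$ exceptions occur with probability at most $2^N(CN^{-1/4})^{\beta N/2}$. This bound survives the union over $V$ and $\lambda$. Otherwise $D_{|V|}\geq4^{-N}\eta^{\beta N}$. On the other hand, if more than $\beta N$ singular values of $A_V-\lambda$ vanish, the AM--GM inequality gives
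\[
D_{|V|}\leq\eta^{2\beta N}\bigl(1+\norm{A_V-\lambda}_{\mathrm{HS}}^2/N\bigr)^N\leq C^N\eta^{2\beta N}.
\]
The two bounds are incompatible for large $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mult}]
We apply Lemma \ref{lem:walk} with $\mathrm S=\C\setminus\{0\}$ and $k=\lceil3\log N\rceil$.

Let $I\subset[N]$ be deterministic. Call a set $S$ \emph{balanced} if each vertex of $S$ has an out-neighbour in $S$, and no vertex of $I\setminus S$ has exactly one out-neighbour in $S$. For $V\supset I$ and $\lambda\neq0$, the support of every vector in $\ker(A_V-\lambda)$ is balanced. Moreover, some vector in this kernel has at least $\mult(A_V,\lambda)$ nonzero entries. The expected number of balanced sets of size $j\leq|I|$ is at most
\begin{equation}\label{eq:balanced}
\binom Nj(jp)^j\bigl(1-jp(1-p)^{j}\bigr)^{|I|-j}\leq\exp\Bigl(j\bigl[1+\log d-(|I|-j)p(1-p)^j\bigr]\Bigr).
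\end{equation}
Suppose that the square bracket is at most $-c$ for all $j\leq j_0$. Then, with high probability, all $V\supset I$ have the following property, which depends only on $A_V$.
\begin{itemize}
\item[($*$)] If $\lambda\neq0$ and $\mult(A_V,\lambda)\geq k$, then both $\ker(A_V-\lambda)$ and $\ker(A_V^\top-\lambda)$ contain a vector with more than $j_0$ nonzero entries.
\end{itemize}
In both cases below, $\Omega_i$ is the event that $M_i$ has property ($*$).

\emph{Large $d$.} Let $\omega$ be a large absolute constant, $n_0=\lfloor N/3\rfloor$, $I=[n_0]$ and $j_0=\omega N/d$. There is $d_0=d_0(\omega)$ such that for $d\geq d_0$ the bracket is at most $1+\log d-d\ee^{-2\omega}/4\leq-1$. Take $M_i=A_{[n_0+i]}$ and $T=N-n_0$. Assumption (a) is trivial, and (b) follows from Lemma \ref{lem:KR}, because $j_0p=\omega$.

\emph{Bounded $d$.} Let $1+\delta\leq d\leq d_0$, so that $1+\log d-d\leq-c$. For a small constant $s>0$, the bracket is negative and bounded away from zero if $|I|=\lceil(1-s)N\rceil$ and $j_0=2sN$. The vectors in ($*$) then have at least $sN$ nonzero entries in $I$.

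Let $D\geq d_0$ be a large constant, and let $\mu$ be the law of i.i.d.\ Bernoulli$(p)$ variables indexed by $I$. Let $\mu'$ be the law of i.i.d.\ Bernoulli$(D/N)$ variables indexed by $I$, conditioned on having at most $2D$ ones. This condition has probability at least $1/2$, so $\mu'\leq2D^{2D}\mu$. Hence $\mu=\pi\mu'+(1-\pi)\mu''$ for $\pi=D^{-2D}/2$ and some probability measure $\mu''$. Sample the rows $A_{xI}$ and columns $A_{Ix}$, $x\notin I$, independently from this mixture. Let $H$ be the set of $x\notin I$ for which both are drawn from $\mu'$. With high probability, $|H|\geq\pi^2sN/2$.

Condition on $H$. Let $\cF_0$ be generated by all entries of $A$ except $A_{xI}$ and $A_{Ix}$ with $x\in H$. Start from $M_0=A_{[N]\setminus H}$ and add the vertices of $H$ one at a time, so that $T=|H|$. We include the bound in assumption (a) in the event $\Omega_0$. It holds with high probability by Lemma \ref{lem:rough}. By Lemma \ref{lem:KR}, the probabilities in (b) are at most $2C(sD)^{-1/2}\leq1/20$ if $D$ is large.

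In both cases, Lemma \ref{lem:walk} gives $\mult(A,\lambda)<2k\leq8\log N$ with high probability.
\end{proof}

\section{Large eigenvector entries of $A$}

Set $m=8\log N$ and $\Delta=(\log N)^2$. With high probability, all in- and out-degrees are at most $\Delta$ and all nonzero eigenvalues have geometric multiplicity at most $m$. From now on, all statements are made on this event. For a normalized eigenvector $\bu$ with eigenvalue $\lambda\neq0$, let
\[
B(t)=\{x:|u_x|\geq t\}.
\]

\begin{lemma}\label{lem:cont}
Let $U\subset[N]$ and $t\geq N^{-1/2}$. The rows of $A$ outside $U$ determine a family $\mathcal B(U,t)$ of at most $N^{C_0}$ sets, each of size at most $2(m+|U|)/t^2$, such that for every $\bu$ the set $B(t)$ is contained in one of them.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:net} to the rows of $A-\lambda$ outside $U$. Take the sets $\{x:P(\lambda')_{xx}\geq t^2/2\}$ for those $\lambda'\in\mathcal N$ with $\Tr P(\lambda')\leq m+|U|$. The claim follows from $\Tr P(\lambda)\leq m+|U|$ and $|u_x|^2\leq P(\lambda)_{xx}\leq P(\lambda')_{xx}+N^{-5}$.
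\end{proof}

By Cayley's formula, the expected number of trees with $n$ vertices in $\mathbb G$, with arbitrary orientation, is at most
\begin{equation}\label{eq:trees}
\binom Nn n^{n-2}(2p)^{n-1}\leq N(2\ee d)^n.
\end{equation}

\subsection{Upper bounds}

Fix $\eps\in(0,1/10)$, and set
\[
t=N^{-1/2+\eps},\qquad B=B(t),\qquad\ell=\Bigl\lfloor\frac{(1+\eps)\log N}{\log(1/d_*)}\Bigr\rfloor.
\]
Note that $|B|\leq N^{1-2\eps}$. For a tree $\tau\subset\mathbb G$, let $g(\tau)$ be the number of edges that are not in $\tau$, have their tail in $\tau$, and have their head in $B$.

\begin{lemma}[Few edges lead to large entries]\label{lem:few}
There is a constant $C_1$ such that, with high probability, for every $\bu$ and every tree $\tau\subset\mathbb G$ with $n$ vertices,
\[
g(\tau)\leq C_1\Bigl(1+\frac{n\log(2d)}{\log N}\Bigr).
\]
\end{lemma}

\begin{proof}
Let first $n\leq N^\eps$, and let $U$ be the vertex set of $\tau$. Condition on $\tau\subset\mathbb G$ and on the rows outside $U$. The number of further edges from $U$ to a given member of $\mathcal B(U,t)$ is binomial with mean at most $4ndN^{-\eps}$. For $b=\lceil C(1+n\log(2d)/\log N)\rceil$, it is at least $b$ with probability at most
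\[
(4\ee ndN^{-\eps}/b)^b\leq N^{-\eps b/2}\leq N^{-C\eps/2}(2d)^{-C\eps n/2}.
\]
For large $C$, this beats the union bound over $\mathcal B(U,t)$, over the trees in \eqref{eq:trees}, and over $n$.

If $n>N^\eps$, cut a depth-first traversal of $\tau$ into $O(nN^{-\eps})$ segments, each spanning a subtree with at most $N^\eps$ vertices. An edge counted by $g(\tau)$ is counted for at least one of these subtrees. Summing their bounds proves the claim.
\end{proof}

Given $\theta,b>0$, we call $S\subset[N]$ a \emph{trap} with root $z\in S$ if $|S|\leq N^{1-\eps}$, each vertex of $S$ has a path to $z$ inside $S$, and at most $\theta|S|+b$ edges enter $S$ from outside.

\begin{lemma}[Traps are shallow]\label{lem:trap}
There is $\theta=\theta(\delta,\eps)\in(0,1/2)$ such that for each fixed $b$, with high probability, every trap $S$ has the following properties. Each path in $S$ that ends at the root has at most $\ell$ vertices. The set $S$ spans at most one cycle, and none if $d\to\infty$.
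\end{lemma}

\begin{proof}
Let $|S|=n\leq N^{1-\eps}$. The number $e$ of edges entering $S$ is independent of the edges inside $S$, and
\[
\P(e\leq\theta n+b)\leq\theta^{-\theta n-b}\,\E\theta^{e}\leq\theta^{-b}\ee^{-(1-\alpha)dn},\qquad\alpha=2\theta+\theta\log(1/\theta).
\]
Let $\cT(x)=\sum_{n\geq1}n^{n-1}x^n/n!$ be the exponential generating function of rooted labelled trees. On $[0,1/\ee]$ it is continuous and satisfies $\cT(x)\leq1$ and $\cT(x)=x\ee^{\cT(x)}$. In particular, $\cT(d\ee^{-d})=d_*$. Put $x=d\ee^{-(1-\alpha)d}$. If $\theta$ is small, then uniformly in $d\geq1+\delta$,
\[
\ee x\leq1-c,\qquad\cT(x)\leq d_*^{1-\eps/2}.
\]
For bounded $d$ this follows by continuity. For large $d$ it follows from $\cT(x)\leq\ee x\leq\ee^{1+\alpha d}d_*$ and $\log(1/d_*)\geq cd$.

A path in $S$ with $\ell+1$ vertices that ends at the root extends to a spanning in-tree of $S$. Rooted trees with a marked vertex at depth $\ell$ have the generating function $\cT^{\ell+1}$. So the expected number of traps with such a path is at most
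\[
\theta^{-b}p^{-1}\cT(x)^{\ell+1}\leq\theta^{-b}N^{1-(1-\eps/2)(1+\eps)}=o(1).
\]
Similarly, the expected number of traps that span at least $i\in\{1,2\}$ edges besides a spanning in-tree is at most
\[
\theta^{-b}p^{-1}\sum_n\frac{n^{n-1}}{n!}x^n(n^2p)^i\leq\theta^{-b}p^{i-1}\sum_nn^4(\ee x)^n.
\]
This is $o(1)$ for $i=2$. It is also $o(1)$ for $i=1$ if $d\to\infty$.
\end{proof}

We now show that very large entries can only sit in traps. Let $F=B(N^{-1/2+3\eps})$. For $z\in F$, let $F_z$ be the set of vertices that have a path to $z$ inside $F$.

\begin{prop}\label{prop:F}
There is $\kappa=\kappa(\delta,\eps)\in(0,1)$ such that with high probability the following holds for every $\bu$ with $0<|\lambda|\leq1+\kappa$. Each path in $F$ has at most $\ell$ vertices. Each $F_z$ spans at most one cycle, and none if $d\to\infty$.
\end{prop}

\begin{proof}
It suffices to show that $F_z$ lies in a trap with root $z$, for $\theta$ from Lemma \ref{lem:trap} and $b=3C_1$. Let $R=\lceil\log N/\log(1+\theta/2)\rceil$, and choose $\kappa$ such that $(1+\kappa)^R\leq N^\eps$. Define
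\[
s_R=t,\qquad s_i=(1+\kappa)s_{i+1}+\Delta t\quad(0\leq i<R).
\]
Then $s_0\leq N^{2\eps}t$. Let $S_i$ be the set of vertices with a path to $z$ inside $B(s_i)$, so that
\[
F_z\subset S_0\subset\dots\subset S_R\subset B.
\]
Since $|B|<N$, there is $i<R$ with $|S_{i+1}|\leq(1+\theta/2)|S_i|$. Put $S=S_i$. Let $e$ be the number of edges entering $S$, and let $W$ be the set of their tails. Form a tree $\tau$ from a spanning in-tree of $S$ and one edge into $S$ from each $y\in W$. Then $e\leq|W|+g(\tau)$.

All but at most $g(\tau)$ vertices $y\in W$ have exactly one out-neighbour in $B$, and this neighbour lies in $S$. For such $y$, the eigenvalue equation gives $|\lambda||u_y|\geq s_i-\Delta t$. Hence $|u_y|\geq s_{i+1}$, that is, $y\in S_{i+1}\setminus S_i$. Therefore $|W|\leq\theta|S|/2+g(\tau)$. By Lemma \ref{lem:few},
\[
e\leq\theta|S|/2+2g(\tau)\leq\theta|S|/2+2C_1+o(1)(|S|+e).
\]
Thus $e\leq\theta|S|+3C_1$, and $S$ is a trap.
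\end{proof}

\subsection{Lower bounds}

\begin{prop}\label{prop:level}
Fix $\eps\in(0,1)$. With high probability, every eigenvector $\bu$ with $\lambda\neq0$ and $\norm{\bu}_\infty=1$ satisfies
\begin{equation}\label{eq:level}
\bigl|\{z:|u_z|\geq3|\lambda|^k\}\bigr|\leq N^\eps d_*^{-k}\qquad\text{for all integers }k\geq1.
\end{equation}
\end{prop}

\begin{proof}
Only the $O(\log N)$ values of $k$ with $Nd_*^k\geq N^\eps$ matter. We fix one of them, and set $j=L=\lceil(\log N)^2\rceil$. Let $\An(o)$ be the set of vertices with a path to $o$, including $o$. Call $o$ \emph{light} if $\An(o)$ has at most $L$ vertices and spans a tree. Call $y$ a \emph{tip} if a path with $k$ vertices leads from $y$ to a light vertex. In that case let $o(y)$ be the smallest such light vertex.

\emph{Step 1: there are many tips.} We perform $\lceil N^{1-\eps/5}\rceil$ explorations in turn. Each starts from a vertex $o$ whose column has not been revealed, and reveals at most $L$ columns of vertices in $\An(o)$. A given in-tree on $n\leq L$ unrevealed vertices is the graph spanned by $\An(o)$ with conditional probability
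\[
p^{n-1}(1-p)^{nN-n+1}=(1+o(1))p^{n-1}\ee^{-dn}.
\]
There are $(1+o(1))N^{n-1}$ ways to choose its non-root labels. So, up to a factor $1+o(1)$, each shape of tree appears with its probability under the Poisson$(d)$ Galton--Watson law. By the definition of $d_*$, this is $d_*/d$ times its probability under the Poisson$(d_*)$ law.

Under the latter law, the size $Z$ of generation $k-1$ satisfies $\P(Z>0)\geq(\E Z)^2/\E Z^2\geq(1-d_*)d_*^{k-1}$. The tree has more than $L$ vertices with probability at most $d_*^{-1}\sum_{n>L}(d_*\ee^{1-d_*})^n\leq\ee^{-cL}$. Hence each exploration finds a new tip with conditional probability at least $cd_*^k/d$. By Chernoff's bound, except with probability $\exp(-N^{\eps/2})$, the number of tips is at least
\[
n_1=N^{1-\eps/4}d_*^k\geq N^{3\eps/4}.
\]

\emph{Step 2: adding edges.} Let $\mathcal G$ be the set of digraphs that satisfy the bounds on degrees and multiplicities, have at least $n_1$ tips, and have an eigenvector violating \eqref{eq:level} for this $k$. For each $G\in\mathcal G$ fix such an eigenvector $\bu$, and let $Z_0$ be the set in \eqref{eq:level}.

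Choose tips $y_1,\dots,y_j$ such that, with $o_i=o(y_i)$, we have $y_i\notin\An(o_{i'})$ for $i\neq i'$. A uniformly random tuple of tips violates this with probability at most $j^2L/n_1=o(1)$. Let $W=\bigcup_i\An(o_i)$. For each $i$, choose $z_i\in Z_0\setminus W$ that is not an out-neighbour of $o_i$. Altogether there are at least $\frac12(n_1N^\eps d_*^{-k}/2)^j\geq\frac12(N^{1+3\eps/4}/2)^j$ choices.

Let $G'$, with adjacency matrix $A'$, be obtained by adding the $j$ distinct edges $o_i\to z_i$. Then $\P(\mathbb G=G')\geq p^j\,\P(\mathbb G=G)$. In both graphs, no edge enters $W$ and $W$ contains no directed cycle. Hence
\[
\mult(A',\lambda)=\mult(A_{W^c},\lambda)=\mult(A,\lambda)\leq m.
\]
Define $\bv^i$ by $v^i_y=\lambda^{-n}$ if the path from $y\in\An(o_i)$ to $o_i$ has $n$ vertices, and $v^i_y=0$ for $y\notin\An(o_i)$. Then $(\lambda-A)\bv^i=\be_{o_i}$. So $\bu'=\bu+\sum_iu_{z_i}\bv^i$ satisfies $A'\bu'=\lambda\bu'$. Moreover, $|u'_{y_i}|\geq2$ and $\bu'=\bu$ outside $W$. Thus $Z'=\{y:|u'_y|>1\}$ contains $y_1,\dots,y_j$ and has at most $jL$ elements.

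\emph{Step 3: recovering $G$ from $G'$.} Given $G'$, there are at most $N$ possibilities for $\lambda$. Apply Lemma \ref{lem:Warren} to the polynomials $|u'_y|^2-1$ on the eigenspace. It leaves at most $(4\ee N)^{2m}$ possibilities for $Z'$, and then at most $(jL)^j$ for $(y_i)$.

We claim that $o_i$ equals $o(y_i)$ computed in $G'$. Indeed, consider a path in $G'$ from $y_i$ that uses a new edge. The first such edge must start at $o_i$, so the path has more than $k$ vertices. Hence the paths with $k$ vertices from $y_i$ are the same in $G$ and $G'$. Furthermore, $o_i$ is light in $G'$, and each vertex that is light in $G'$ is light in $G$. This proves the claim.

Finally, there are at most $(\Delta+1)^j$ possibilities for $(z_i)$, and these data determine $G$. Double counting gives
\[
\tfrac12\bigl(pN^{1+3\eps/4}/2\bigr)^j\,\P(\mathbb G\in\mathcal G)\leq N(4\ee N)^{2m}\bigl(jL(\Delta+1)\bigr)^j=N^{o(j)}.
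\]
Thus $\P(\mathbb G\in\mathcal G)\leq N^{-\eps j/2}$, and a union bound over $k$ completes the proof.
\end{proof}

\section{Proofs of main results}

\subsection{Proof of Theorem \ref{thm:M}}

For (i), an eigenvector $\bu$ of $M$ with eigenvalue $|w|\geq\delta$ lies in $E(w')$, where $w'=w+f/N$ and $|w'|\geq\delta/2$. By Proposition \ref{prop:away}, $\psi(\bu)\leq\cC\sigma(\bu)$ and $\dim E(w')\leq\cC\log N$. Now \eqref{eq:rows} with $S=\{x\}$ and \eqref{eq:b}, both with $a=1$, give
\[
|w'||u_x|\leq|b|+|(X\bu)_x|\leq|w'|\sigma(\bu)+\cC\Bigl(\sqrt{\log N}+\frac{\log N}{\sqrt d}\Bigr)\sigma(\bu).
\]
This proves (i).

For (ii), by part (i) it remains to treat $|w|\leq\delta_0/2$. Apply Proposition \ref{prop:near} at all points of an $\eta_*$-net of the disc of radius $\delta_0$. Choose a net point $w_0$ with $|w+f/N-w_0|\leq\eta_*$. Put $Y=X-w_0+f\be\be^*$ and $Q=Q_{\eta_*}(Y)$. Then $\norm{Y\bu}_2\leq\eta_*$, so $\langle\bu,Q^{-1}\bu\rangle\leq2$. By the Cauchy--Schwarz inequality,
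\[
|u_x|^2\leq Q_{xx}\langle\bu,Q^{-1}\bu\rangle\leq\cC(\log N)/N.\tag*{\qed}
\]

\subsection{Proof of Theorem \ref{thm:A}}

\begin{proof}[Proof of (i)]
Let
\[
r=\Bigl\lceil\frac{2\log\log N}{\log(1+\delta)}\Bigr\rceil,\qquad n_*=(\log N)^2(2d)^r,\qquad t^2=\frac{4dn_*^2}{N}.
\]
Let $U_i(x)$ be the set of vertices at directed distance $i$ from $x$. With high probability the following three facts hold for all $x,y$ and $i\leq r$.

First, $|U_i(x)|\leq(\log N)^2(2d)^i\leq n_*$. This follows from Chernoff's bound by induction on $i$.

Second, $(A^r)_{xy}\leq2$. By \eqref{eq:trees}, the expected number of connected subgraphs with at most $3r+1$ vertices and two cycles is $N^{-1+o(1)}$. So any three walks of length $r$ from $x$ to $y$ lie in a connected graph with at most one cycle. If there is no directed cycle in this graph, walks are paths and at most two join $x$ to $y$. If the cycle is directed, a walk from $x$ to $y$ is determined by its length.

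Third, for every $\bu$ at most $\log N$ edges lead from $U_i(x)$ to $B(t)$. Indeed, the event $U_i(x)=U$ depends only on the rows outside $U$. Given these rows, if $|U|\leq n_*$, the number of edges from $U$ to a member of $\mathcal B(U,t)$ is binomial with mean at most one. It exceeds $\log N$ with probability at most $(\ee/\log N)^{\log N}$, which allows a union bound.

Choose $x$ with $|u_x|=\norm{\bu}_\infty$. From $\lambda^{r+1}\bu=A^{r+1}\bu$ we obtain
\[
(\log N)^2\norm{\bu}_\infty\leq2\sum_{i=0}^r\sum_{y\in U_i(x)}\sum_zA_{yz}|u_z|\leq2(r+1)\bigl(\norm{\bu}_\infty\log N+n_*\Delta t\bigr).
\]
Since $r=o(\log N)$, this gives $\norm{\bu}_\infty\leq n_*\Delta t$, as claimed.
\end{proof}

\begin{proof}[Proof of (ii)]
We may assume $\eps<1/10$. By part (i), applied with $\min\{\kappa,\delta\}$ in place of $\delta$, we may also assume $|\lambda|\leq1+\kappa$. If $F$ is empty, we are done. Otherwise choose $x\in F$ with $|u_x|=\norm{\bu}_\infty$.

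By Proposition \ref{prop:F}, each strongly connected component of $F$ is a vertex or a directed cycle, and cycles are absent if $d\to\infty$. So $\lambda-A_F$ is invertible. The eigenvalue equation gives
\begin{equation}\label{eq:solve}
|u_x|\leq\Delta N^{-1/2+3\eps}\sum_{z\in F}\bigl|(\lambda-A_F)^{-1}_{xz}\bigr|.
\end{equation}
Walks in $F$ that end at $z$ stay in $F_z$. Each of them arises uniquely from a path by inserting turns around the directed cycle of $F_z$, if there is one. Summing the Neumann series for large $|\lambda|$, we obtain the identity of rational functions
\[
(\lambda-A_F)^{-1}_{xz}=\sum_{P}\chi_P\,\lambda^{-|P|}.
\]
Here $P$ runs over the paths in $F$ from $x$ to $z$, and $|P|\leq\ell$ is the number of vertices of $P$. The factor $\chi_P$ is $(1-\lambda^{-k})^{-1}$ if $P$ meets a directed cycle of length $k$, and $1$ otherwise. Under our hypothesis, $|\chi_P|\leq2\log N$.

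It remains to count the paths. Since $\ell\log(2d)\leq C\log N$, Lemma \ref{lem:few} gives $g(P)\leq C$ for every path $P$ in $F$. Grow a path in $F$ from $x$ at random, choosing uniformly among the $b_i$ possible extensions at step $i$. Along any path $P$ we have $\sum_i(b_i-1)\leq g(P)$. So $P$ is reached with probability $\prod_ib_i^{-1}\geq2^{-C}$. Hence there are at most $2^C$ paths from $x$ of each length, and \eqref{eq:solve} yields
\[
\norm{\bu}_\infty\leq N^{-1/2+4\eps}\max\{1,|\lambda|^{-\ell}\}.
\]
If $\gamma(\lambda)<1$, then $\max\{1,|\lambda|^{-2\ell}\}\leq N^{\gamma(\lambda)+\eps}$. If $\gamma(\lambda)=1$, the claim is trivial. As $\eps$ is arbitrary, (ii) follows.
\end{proof}

\begin{proof}[Proof of (iii)]
The claim is trivial for $|\lambda|\geq1$. Otherwise rescale to $\norm{\bu}_\infty=1$. Put $\gamma=\gamma(\lambda)$, $\rho=d_*^{\gamma/2}\geq|\lambda|$ and $k_0=\lceil\log N/\log(1/d_*)\rceil$. Group the entries of $\bu$ according to the intervals $[3\rho^k,3\rho^{k-1})$. By Proposition \ref{prop:level} and $1/d_*\leq\ee^d$,
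\[
\norm{\bu}_2^2\leq9N\rho^{2k_0}+9\sum_{k=1}^{k_0}\rho^{2(k-1)}N^\eps d_*^{-k}\leq9N^{1-\gamma}+9k_0\,\ee^dN^{1-\gamma+\eps}.
\]
As $\eps$ is arbitrary, (iii) follows.
\end{proof}

\subsection{Proofs of Corollary \ref{cor:threshold} and Proposition \ref{prop:rate}}

\begin{proof}[Proof of Corollary \ref{cor:threshold}]
In (i) we have $\gamma(\lambda)=o(1)$, so Theorem \ref{thm:A} (ii) applies. In (ii) we have $\gamma(\lambda)\geq\delta$. If $d\leq\frac\delta2\log N$, the claim follows from Theorem \ref{thm:A} (iii). Otherwise, \eqref{eq:level} with $k=1$ and $\eps=\delta/2$ gives
\[
\norm{\bu}_2^2\leq\bigl(N^{\delta/2}\ee^d+9N|\lambda|^2\bigr)\norm{\bu}_\infty^2\leq\bigl(N^{1-\delta/2}+9N^{1-\delta^2}\bigr)\norm{\bu}_\infty^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rate}]
Let $J=[\lceil N^{1-\delta/2}\rceil]$, and let $W$ be the set of vertices in $J$ with in-degree zero. With high probability, $|W|\geq N^{\delta/2}/2$. Condition on all entries of $A$ except the $A_{xz}$ with $x\in W$ and $z\notin J$. These remain i.i.d.\ Bernoulli$(p)$.

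Rescale $\bu$ to $\sigma(\bu)=1$. By Propositions \ref{prop:away} and \ref{prop:mult} and by \eqref{eq:PZ}, with high probability $\bu|_{W^c}$ belongs to the following set $\mathcal V$, for some constant $c>0$. The set $\mathcal V$ consists of the vectors of norm at most $\sqrt N$ that lie in an eigenspace of $A_{W^c}$ of dimension at most $m$, and have at least $cN$ entries outside $J$ of modulus at least $1/2$. It is determined by the conditioning, and it contains an $N^{-1}$-net of size $N^{Cm}$.

Let $c_1=\min\{c/5,\delta/12\}$ and $D=\lfloor c_1\log N/\log(2d^{-1}\log N)\rfloor$. Fix $\bv$ in the net. There are $\zeta\in\{\pm1,\pm\ii\}$ and a set $Z\subset J^c$ of size $\lceil c_1N\rceil$ on which $\re\zeta v_z\geq1/3$. A vertex $x\in W$ has no edge to $Z$ with probability at least $N^{-2c_1}$. It has exactly $D$ such edges with probability at least $(c_1d/D)^DN^{-2c_1}\geq N^{-3c_1}$. Given the edges from $x$ to $Z^c$, one of these two events forces $|\sum_zA_{xz}v_z|\geq D/6$.

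So the probability that no $x\in W$ satisfies this bound is at most $\exp(-N^{\delta/4}/2)$, which beats the size of the net. Passing from the net to $\bu$, we find $x\in W$ with $|\lambda u_x|\geq D/6-1$. Since $|\lambda|\leq2\sqrt d$ and $D\to\infty$, the claim follows.
\end{proof}

\section{Proofs of preliminaries}\label{sec:proofs_prelim}

\begin{proof}[Proof of Lemma \ref{lem:net}]
Let $r$ be the maximal rank of $Y_0-\lambda Y_1$ over $\lambda\in\C$. We may assume $r\geq1$. Choose $r$ rows, forming a matrix $Z=Z(\lambda)$, that contain an $r\times r$ minor which does not vanish identically. Put the at most $N$ zeros of this minor into $\mathcal N$. For all other $\lambda$,
\[
P(\lambda)=1-Z^*(ZZ^*)^{-1}Z.
\]
So the real and imaginary parts of the entries of $P(\lambda)$ have the form $q_i/q$, $i\in[2N^2]$. Here $q=\det ZZ^*>0$, and $q$ and the $q_i$ are real polynomials in $(\re\lambda,\im\lambda)$ of degree at most $2N$. By Lemma \ref{lem:Warren}, the polynomials $q_i-jN^{-7}q$, with integers $|j|\leq N^7$, have at most $N^C$ sign patterns. Add to $\mathcal N$ one representative of each pattern that is attained off the zeros of the minor. If $\lambda$ and $\lambda'$ have the same pattern, then the entries of $P(\lambda)-P(\lambda')$ have modulus at most $2N^{-7}$, and the claim follows.
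\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:walk}]
Write $m_j=\mult(M_j,\lambda)$. Appending a row and a column raises the rank by $0$, $1$ or $2$, so $|m_{j+1}-m_j|\leq1$. If $\mathbf r_j^\top\bu\neq0$ and $\mathbf c_j^\top\bv\neq0$, then the new row and column lie outside the row and column spaces of $M_j-\lambda$, respectively. In that case the rank rises by $2$, and $m_{j+1}=m_j-1$. So for $\cF_j$-measurable $\lambda\in\mathrm S$, on $\Omega_j\cap\{m_j\geq k\}$,
\[
\E\bigl[\ee^{m_{j+1}-m_j}\bigm|\cF_j\bigr]\leq\tfrac9{10}\ee^{-1}+\tfrac1{10}\ee\leq\ee^{-1/2}.
\]
Fix $i<T$, condition on $\cF_i$, and let $\lambda\in\mathrm S$ be an eigenvalue of $M_i$. Then
\[
\ee^{m_j+(j-i)/2}\prod_{i\leq l<j}\mathbf 1_{\Omega_l\cap\{m_l\geq k\}},\qquad i\leq j\leq T,
\]
is a supermartingale. Hence, with conditional probability at most $\ee^{m_i-2k-(T-i)/2}$, all these indicators equal one and $m_T\geq2k$. This bound is at most $\ee^{-k}$ if $m_i=k$, and also if $i=0$ and $m_0\leq T/2$.

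Now suppose that all $\Omega_l$ occur and $m_T\geq2k$ for some $\lambda\in\mathrm S$. Let $i$ be minimal such that $m_l\geq k$ for all $l\geq i$. Then $i<T$, the number $\lambda$ is an eigenvalue of $M_i$, and either $i=0$ or $m_i=k$. A union bound over the at most $N^2$ pairs $(i,\lambda)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ball}]
We may assume that $s=s(R)$ is larger than any given constant. Let $\mathbf g$ be a centred circular complex Gaussian vector with covariance $R$, independent of $\xi$. Since $\ee^{-\langle\bv,R\bv\rangle}=\E\,\ee^{2\ii\re\langle\mathbf g,\bv\rangle}$,
\[
\E\,\ee^{-N\langle\xi-\mathbf z,R(\xi-\mathbf z)\rangle}\leq\E\prod_y|\phi_y(g_y)|,\qquad\phi_y(g)=\E\,\ee^{2\ii\sqrt N\re\bar g\xi_y}.
\]
Let $y$ be a non-exceptional index. The quadratic form $g\mapsto\E(\re\bar g\xi_y)^2$ on $\C\cong\mathbb R^2$ has trace $1/N$. So it is at least $(\re\bar\zeta_yg)^2/(2N)$ for some $|\zeta_y|=1$. If $|g|\leq\varrho:=\sqrt{d/N}/(2K)$, then $\vartheta=2\sqrt N\re\bar g\xi_y$ is bounded by one. With an independent copy $\vartheta'$, we get
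\[
|\phi_y(g)|^2=\E\cos(\vartheta-\vartheta')\leq1-\tfrac12\E\vartheta^2\leq1-(\re\bar\zeta_yg)^2.
\]
Therefore $\prod_y|\phi_y(g_y)|\leq\ee^{-\Phi(\mathbf g)^2/2}$, where
\[
\Phi(\mathbf g)^2=\sum_y\min\bigl\{|\re\bar\zeta_yg_y|,(\varrho-|g_y|)_+\bigr\}^2
\]
and the sum omits the exceptional index. If $R_{yy}\leq2d/N$, the $y$-th summand has expectation at least $cR_{yy}$. This is seen by restricting to the event $|g_y|\leq\sqrt{R_{yy}}/(8K)$. Hence $\E\Phi^2\geq c(s-1)$.

The function $\Phi$ is $1$-Lipschitz and $R\leq1$. Gaussian concentration thus gives $\E\Phi\geq c\sqrt s$ and $\P(\Phi\leq\frac12\E\Phi)\leq2\ee^{-cs}$. So $\E\,\ee^{-\Phi^2/2}\leq C\ee^{-cs}$, and the lemma follows from Markov's inequality.
\end{proof}

\appendix
\section{Appendix}

We record two classical results in the form in which they are used above.

\begin{lemma}[Warren \cite{War}]\label{lem:Warren}
Let $q_1,\dots,q_s$ be real polynomials of degree at most $D$ in $k\leq s$ variables. Then the vector $(\mathbf 1_{q_i(x)>0})_{i\leq s}$ takes at most $(4\ee Ds/k)^k$ values as $x$ ranges over $\mathbb R^k$.
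\end{lemma}

Warren counts patterns of nonzero signs. The version above follows by subtracting a small positive constant from each $q_i$.

\begin{lemma}[Kolmogorov--Rogozin \cite{Rog}]\label{lem:KR}
Let $\xi_1,\dots,\xi_n$ be independent complex random variables with $\sup_z\P(\xi_i=z)\leq1-p_i$. Then $\sup_z\P(\sum_i\xi_i=z)\leq C(\sum_ip_i)^{-1/2}$ for an absolute constant $C$.
\end{lemma}

For real variables, this is the Kolmogorov--Rogozin inequality in the limit of vanishing interval length. The complex case follows by projecting onto a line. For all but countably many directions, the projection does not increase the largest atom of any $\xi_i$.

\end{document}
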